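\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\newcommand{\M}{\mathbb{M}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ms}{\dot{\mathrm{SS}}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\coker}{\operatorname{coker}}

\title{Zollfrei causal geometries and Seifert fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The space of solutions of a third-order ordinary differential equation carries a causal geometry, which is a conformal Lorentzian structure when the W\"unschmann invariant vanishes. Such a geometry is Zollfrei if its null geodesics close up and form a circle fibration. Guillemin conjectured that closed Zollfrei Lorentzian three-manifolds are covered by $S^2\times S^1$, and Suhr found counterexamples on all nontrivial orientable circle bundles over orientable surfaces. We prove that, up to finite covers, circle bundles are the only possibility. No symmetry or causality hypothesis is made, and the W\"unschmann invariant need not vanish. In particular, no closed hyperbolic three-manifold is Zollfrei. We first show that the contact structure on the space of null geodesics is tight. We then use microlocal sheaves to show that a solution curve contained in a Darboux chart has rotation number zero, and deduce that the null geodesics have infinite order in the fundamental group whenever that group is infinite.
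\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global geometry of third-order equations
$$y'''=F(x,y,y',y'')$$
up to contact transformations. Holland and Sparling \cite{HS} showed that the three-dimensional space of solutions $\M$ carries a field of cones, called a \emph{causal geometry}, whose null geodesics are the pencils of mutually tangent solutions. Locally, every causal geometry arises in this way. The cones are quadratic exactly when the W\"unschmann invariant vanishes, and one then recovers the conformal Lorentzian structure of Chern \cite{Chern} and of Frittelli, Kozameh and Newman \cite{FKN}. The correspondence is expressed by a double fibration
$$\T\longleftarrow\Sb\longrightarrow\M,$$
in which $\Sb$ is the bundle of null directions and the \emph{twistor space} $\T$ is the contact manifold of null geodesics. For the equation $y'''=0$ the whole picture can be compactified: $\T$ becomes $\R P^3$, $\M$ becomes compactified Minkowski space, and both maps become circle bundles. The question addressed here is which other closed three-manifolds can play the role of $\M$.

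For Lorentzian metrics this question is due to Guillemin \cite{Guillemin}, who called a metric \emph{Zollfrei} when its null geodesics form a fibration by circles. He conjectured that a closed Zollfrei three-manifold is diffeomorphic to $S^2\times S^1$ or to one of its three quotients by an involution. Suhr \cite{Suhr} proved a weaker version of the conjecture when the universal cover is globally hyperbolic. He also disproved it in general, by constructing Zollfrei metrics on every nontrivial orientable circle bundle over a closed orientable surface. He described the problem of determining the possible diffeomorphism types as wide open. To our knowledge, no restriction on the fundamental group has been available without a further hypothesis on the metric.

The difficulty lies in one case. The null geodesics all represent a single element of $\pi_1(\M)$, which is central after passing to a finite cover. If this element has infinite order, then $\M$ is Seifert fibered by the theorem of Casson--Jungreis and Gabai. But nothing evident prevents every light ray from closing up in a contractible loop, and that would impose no algebraic condition on $\pi_1(\M)$. We rule this out using the contact geometry of $\T$.

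Section \ref{Zollfrei} sets up the double fibration. Its essential feature is that $\Sb$ is an embedded hypersurface in the cosphere bundle of $\M$, so that contact isotopies of $\T$ lift to that bundle. In Section \ref{Tightness} an overtwisted disc in $\T$ is lifted to a plastikstufe, which shows that $\T$ is tight. Section \ref{Sheaves} constructs a sheaf on $\M$ supported near a closed null geodesic. In Section \ref{Rotation} this sheaf is moved by lifted isotopies and restricted to a point $P\in\M$. The result is a sheaf on the $(x,y)$-plane that is singular exactly along the solution curve $P$, and its existence forces that curve to have rotation number zero. Section \ref{Topology} shows that contractible light rays would force the rotation number to be nonzero.

The results are as follows. Definitions are given in Section \ref{Zollfrei}.

\begin{theorem}\label{main}
A closed connected three-manifold that carries a Zollfrei causal geometry is finitely covered by a circle bundle over a closed surface. In particular, this holds for every closed Zollfrei Lorentzian three-manifold.
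\end{theorem}

Theorem \ref{main} is deduced from a statement about the null geodesics themselves.

\begin{theorem}\label{rays}
Let $\M$ be a closed, connected, oriented three-manifold with a time-oriented Zollfrei causal geometry.
\begin{enumerate}
\item The contact structure on $\T$ is tight.
\item If $\pi_1(\M)$ is infinite, then the null geodesics represent a central element of infinite order in $\pi_1(\M)$.
\end{enumerate}
\end{theorem}

Thus there are no Zollfrei metrics on hyperbolic manifolds, on Sol manifolds, or on nontrivial connected sums of orientable manifolds other than $\R P^3\#\R P^3$. Combining Theorem \ref{main} with Suhr's examples and the standard metric on $S^2\times S^1$ gives the following.

\begin{corollary}
Let $\M$ be a closed three-manifold that is not finitely covered by $\Sigma\times S^1$ for a surface $\Sigma$ of positive genus. Then some finite cover of $\M$ carries a Zollfrei Lorentzian metric if and only if $\M$ has one of the geometries $S^3$, $S^2\times\R$, $\mathrm{Nil}$ or $\widetilde{SL}_2$.
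\end{corollary}

The products excluded in the corollary are not decided here; see Section \ref{Remaining}.

\section{Zollfrei causal geometries}\label{Zollfrei}

All manifolds are smooth and connected. An \emph{oval} in a projective plane is the boundary of a compact convex body in an affine chart, smooth and with nowhere vanishing curvature. A \emph{causal geometry} on a three-manifold $\M$ is a smooth family of ovals $C_P\subset\mathbb{P}T_P\M$. This is the structure of \cite{HS}, with the indicatrix required to close up. The dual curves $\tilde C_P\subset\mathbb{P}T^*_P\M$ are again ovals, and their union is a hypersurface $\Sb\subset\mathbb{P}T^*\M$. The characteristic curves of $\Sb$ project to the \emph{null geodesics} of $\M$. The geometry is \emph{Zollfrei} if the characteristic curves are the fibers of a circle bundle
$$\pi:\Sb\to\T.$$
When the ovals are conics, this is Guillemin's notion for conformal Lorentzian metrics.

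The Zollfrei property passes to finite covers. From now on we therefore assume that $\M$ is oriented and time-oriented, meaning that one nappe of the cone over $\tilde C_P$ has been chosen continuously. Let $N\subset T^*\M\setminus0$ be the union of these nappes, so that $\Sb=N/\R_+$ is a hypersurface in the cosphere bundle $ST^*\M$. Both circle bundles $\Sb\to\M$ and $\Sb\to\T$ are then oriented. Let $V$ and $X$, respectively, be nonvanishing vector fields tangent to their fibers. Until Section \ref{Topology}, $\M$ is Zollfrei but need not be compact.

\subsection{The twistor space}

Let $\lambda$ be the canonical one-form on $T^*\M$. The local content of the next lemma is in \cite[Section 4]{HS}.

\begin{lemma}\label{twistor}
\begin{enumerate}
\item There are a contact form $\alpha$ on $\T$ and a circle bundle $(\pi,r):N\to\T\times\R_+$, whose fibers are the characteristics of $N$, such that $\lambda|_N=r\,\pi^*\alpha$.
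\item Put $\xi=\ker\alpha$, and let $S(\xi)$ be its bundle of rays. The map
$$G:\Sb\to S(\xi),\qquad G(s)=\R_+\,d\pi(V_s),$$
is a covering map of some finite degree $d\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The characteristics of $N$ are the orbits of the Hamiltonian field of a homogeneous defining function. By Euler's identity, this field annihilates and preserves $\lambda|_N$. Hence $\ker\lambda$ descends to a cooriented plane field $\ker\alpha$ on $\T$. Write $\lambda|_N=r\,\pi^*\alpha$ with $r>0$. The function $r$ is homogeneous of degree one. It is constant along characteristics, because both $\lambda|_N$ and $\pi^*\alpha$ are invariant. Since $d\lambda|_N$ has rank four, $\alpha$ is a contact form. This proves (1).

Near a point of $N$, choose coordinates $(t,z)\in\R\times\R^2$ on $\M$ with $t$ increasing along the null geodesic, and let $(\tau,\zeta)$ be the dual coordinates. Then $N$ is locally given by $\tau+h(t,z,\zeta)=0$, with $h$ homogeneous of degree one in $\zeta\neq0$. Modulo the Euler field, we may take
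$$X=\partial_t+h_\zeta\cdot\partial_z-h_z\cdot\partial_\zeta,\qquad V=w\cdot\partial_\zeta,$$
where $w$ is not parallel to $\zeta$. The projection of $[V,X]$ to $\M$ is $(h_{\zeta\zeta}w)\cdot\partial_z$. It is nonzero because the oval has nonzero curvature. Thus $X$, $V$ and $[V,X]$ are independent.

Since $\lambda(V)=0$, the vector $d\pi(V)$ is a nonzero element of $\xi$. The independence just proved says that it rotates with nonzero speed along each fiber of $\pi$. So $G$ restricts to a covering on each fiber, and (2) follows.
\end{proof}

For $O\subset\T$, write $N_O\subset N$ for the preimage of $O\times\R_+$. If $O$ is a Legendrian knot, then $N_O$ is a connected conic Lagrangian submanifold of $T^*\M\setminus0$.

\begin{lemma}\label{lift}
Let $Y$ be a compactly supported, possibly time-dependent, contact vector field on $\T$. There is a homogeneous Hamiltonian field on $T^*\M\setminus0$, supported over a compact subset of $\M$, that is tangent to $N$ and whose restriction to $N$ projects to $Y$.
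\end{lemma}

\begin{proof}
The function $r\,\pi^*(\alpha(Y))$ on $N$ is homogeneous of degree one. It is supported over a compact set, because $\pi$ is proper. Since $\Sb$ is a closed embedded hypersurface of $ST^*\M$, this function extends to a function on $T^*\M\setminus0$ with the same two properties. The extension is constant along the characteristics of $N$, so its Hamiltonian field is tangent to $N$. By Lemma \ref{twistor}(1), this field projects to the Hamiltonian field of $r\,\alpha(Y)$ on $\T\times\R_+$, which is the lift of $Y$.
\end{proof}

\subsection{Skies}

For $P\in\M$, the map $\pi$ restricted to the fiber $\Sb_P$ is an immersed Legendrian circle $L_P$ in $\T$. Following Low \cite{Low}, we call it the \emph{sky} of $P$. In Darboux coordinates it is the prolongation of the solution represented by $P$. Its lift to $S(\xi)$ by tangent rays is $G|_{\Sb_P}$.

\begin{lemma}\label{embedded}
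For almost every $P\in\M$, the sky $L_P$ is embedded.
\end{lemma}

\begin{proof}
Suppose that $s_1\ne s_2$ in $\Sb_{P_0}$ have the same image in $\T$. Choose Darboux coordinates $(x,y,p)$ at that image, with contact form $dy-p\,dx$, in which neither branch of $L_{P_0}$ is tangent to the $p$-axis. For $P$ near $P_0$, the two branches of $L_P$ are then the one-jets of functions $f_1(x;P)$ and $f_2(x;P)$.

Near $s_i$, the pullback of $dy-p\,dx$ to $\Sb$ is $d_Pf_i$. By Lemma \ref{twistor}(1), at $s_i$ this covector is a nonzero multiple of $s_i$. Distinct points of an oval represent independent covectors, so $g=f_1-f_2$ satisfies $d_Pg\neq0$. Thus $\{g=0\}$ is a smooth hypersurface in the space of pairs $(x,P)$.

The two branches meet when $g=g_x=0$, that is, at a critical point of the projection of this hypersurface to $\M$. By Sard's theorem, the corresponding points $P$ form a null set. Countably many such neighborhoods cover all the pairs $(s_1,s_2)$.
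\end{proof}

\section{Tightness of the twistor space}\label{Tightness}

A \emph{plastikstufe} in a contact five-manifold is an embedded $D^2\times S^1$ on which the contact form restricts to a positive multiple of the pullback of a one-form on $D^2$ defining the characteristic foliation of an overtwisted disc. This foliation has one elliptic singular point, and the boundary is its only closed leaf. Niederkr\"uger \cite[Theorem 1]{Niederkruger} proved that a closed contact manifold containing a plastikstufe has no semipositive symplectic filling, and in particular no exact one. The following use of his theorem is close to Presas's construction of plastikstufes by carrying an overtwisted disc around a loop \cite{Presas}.

\begin{proposition}\label{tight}
The contact manifold $(\T,\xi)$ is tight.
\end{proposition}

\begin{proof}
Suppose that $D\subset\T$ is an overtwisted disc. Then $\pi^{-1}(D)\cong D\times S^1$ is embedded in $\Sb\subset ST^*\M$. By Lemma \ref{twistor}(1), the contact form of $ST^*\M$ restricts to it as a positive multiple of $\pi^*(\alpha|_D)$. So it is a plastikstufe.

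This plastikstufe lies over the interior of a compact three-dimensional submanifold with boundary in $\M$. Let $\M'$ be the double of that submanifold. Then $ST^*\M'$ also contains the plastikstufe. But $ST^*\M'$ is exactly filled by the unit disc bundle of $T^*\M'$, a contradiction.
\end{proof}

\section{Sheaves}\label{Sheaves}

Fix a field $\kk$. A \emph{sheaf} will mean an object of the unbounded derived category of sheaves of $\kk$-vector spaces, and $\ms(\mathcal F)$ denotes the microsupport with the zero section removed. We use the following standard facts. They are stated for bounded complexes in \cite{KS} and \cite{GKS}; for the extension of the theory to unbounded complexes see \cite{RS}, and also \cite{Guillermou}.

\begin{enumerate}[\bf S1.]
\item A sheaf is locally constant on any open set over which $\ms$ is empty. The microsupport of a direct sum is contained in the closure of the union of the microsupports. \cite[Chapter V]{KS}

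\item Suppose $\ms(\mathcal F)\subset\Lambda$, a closed conic Lagrangian submanifold. At each point of $\Lambda$, $\mathcal F$ has a \emph{microstalk}, a complex of vector spaces defined up to shift. Where $\Lambda$ consists of one conormal ray bundle of a hypersurface, we normalize the microstalk as the cone of the generization map between the stalks on the two sides. Microstalks at points joined by a path in $\Lambda$ differ by a shift. Between normalized points this shift is, up to a universal sign, the Maslov index of the path relative to the cotangent fibers. \cite[Section 7.5]{KS}

\item With $\mathcal F$ and $\Lambda$ as in S2, let $Z$ be a submanifold of the base. Suppose that $\Lambda$ contains no covector conormal to $Z$, that the projection of $\Lambda$ to the base is transverse to $Z$, and that restriction of covectors embeds $\Lambda|_Z$ in $T^*Z$. Then $\ms(\mathcal F|_Z)$ is contained in the image of $\Lambda|_Z$, and corresponding microstalks agree up to shift. \cite[Proposition 5.4.13 and Section 7.5]{KS}

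\item Let $\Psi_c$ be a smooth family of homogeneous symplectomorphisms of $T^*Q\setminus0$, parameterized by an open box $B\ni0$ in a Euclidean space, with $\Psi_0=\mathrm{id}$. For every sheaf $\mathcal F$ on $Q$ there is a sheaf $\mathcal K$ on $Q\times B$ with $\mathcal K|_{Q\times\{0\}}\cong\mathcal F$ and
$$\ms(\mathcal K)=\Big\{\Big(\Psi_c(\eta);\ c,\ -\sum_i\lambda\big(\partial_{c_i}\Psi_c(\eta)\big)\,dc_i\Big):\ \eta\in\ms(\mathcal F),\ c\in B\Big\}.$$
This is the theorem of Guillermou, Kashiwara and Schapira \cite[Section 3]{GKS}.
\end{enumerate}

Suppose that, in S4, $\ms(\mathcal F)$ lies in a connected conic Lagrangian submanifold. Then S2 and S3 show that $\mathcal K$ and all its restrictions to $Q\times\{c\}$ have the same microstalk as $\mathcal F$, up to shift.

With $d$ as in Lemma \ref{twistor}, put
$$E=\bigoplus_{n\in\Z}\kk[2dn].$$
A sheaf as in S2 is \emph{of type $E$} if all its microstalks along $\Lambda$ are shifts of $E$.

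\subsection{A sheaf along a closed null geodesic}

The idea is to place a small lens across a null geodesic and let light carry it around infinitely many times, in both directions.

\begin{lemma}\label{tube}
Every nonempty open subset of $\T$ contains a Legendrian knot $O$ for which there is a sheaf $\mathcal F$ on $\M$ with $\ms(\mathcal F)\subset N_O$, of type $E$.
\end{lemma}

\begin{proof}
Choose a point $l$ of the open set, and parameterize the circle $\pi^{-1}(l)$ by $t\in\R/\Z$. Its projection to $\M$ is an immersed loop. Since $\M$ is oriented, this loop extends to a local diffeomorphism
$$\iota:(\R/\Z)\times\{z\in\R^2:|z|<1\}\to\M,$$
the loop being $z=0$. The covectors along the characteristic annihilate its velocity, so they have the form $(\tau,\zeta)=(0,\zeta(t))$ with $\zeta(t)\ne0$. We may assume that $\zeta(0)=dz_2$.

Near these covectors, $N$ is a graph $\tau=-h(t,z,\zeta)$. Extend $h$ from a smaller conic neighborhood to a function on $\R\times(T^*\R^2\setminus0)$ that is homogeneous in $\zeta$, periodic in $t$, and zero for $|z|\ge\frac12$. Let $\varphi_t$ be its Hamiltonian isotopy. The trajectories of $\varphi_t$ near $(0,\zeta(t))$ are characteristics of $N$. A neighborhood of $(0,dz_2)$ in $ST^*\R^2$, viewed in the slice $t=0$, is transverse to them, and is thereby identified with a neighborhood of $l$ in $\T$. Since the characteristics form a circle bundle, $\varphi_1$ is the identity near the ray through $(0,dz_2)$.

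For small $\delta>0$, put $u(z_1)=(\delta^2-z_1^2)^{3/2}$. Let $\mathcal F_0$ be the constant sheaf on the lens
$$\{|z_1|<\delta,\ -u(z_1)\le z_2<u(z_1)\},$$
extended by zero. Then $\ms(\mathcal F_0)$ is the cone over the Legendrian knot $O$ of upward conormals to the boundary of the lens, and the microstalk is $\kk$ up to shift. As $\delta\to0$, this knot shrinks to $l$.

Apply S4 to $\mathcal F_0$ and $\varphi_t$, obtaining a sheaf $\mathcal K$ on $\R\times\R^2$. For small $\delta$, the Lagrangian $\Lambda=\ms(\mathcal K)$ is invariant under $t\mapsto t+1$ and lies over $|z|<\frac14$. Its quotient by this translation is mapped by $\iota$ bijectively onto $N_O$. By S1, $\mathcal K$ is locally constant on the connected set $|z|>\frac14$. It vanishes there at $t=0$, so it vanishes there identically.

Take a point of $\Lambda$ over an interior point of the lower arc of the lens at $t=0$, and follow its characteristic to $t=1$. Along this path, the tangent space of $\Lambda$ contains the Euler field and the characteristic direction. The tangent space of the cotangent fiber meets the span of these two directions in the Euler line only. Symplectic reduction by this span turns the tangent space of $\Lambda$ into a fixed line in a contact plane of $\T$, namely the tangent to $O$. It turns the tangent space of the cotangent fiber into the line spanned by $d\pi(V)$. By Lemma \ref{twistor}(2), the latter line rotates monotonically through $d$ full turns. The Maslov index of the path is therefore $\pm2d$. By S2, the normalized microstalks of $\mathcal K$ at the translates $t=n$ of our point are $\kk[m\pm2dn]$, for a fixed integer $m$.

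Let $\varpi:\R\times\R^2\to(\R/\Z)\times\R^2$ be the projection. Locally, $\varpi_!\mathcal K$ is the direct sum of all the translates of $\mathcal K$. By S1, $\ms(\varpi_!\mathcal K)\subset\Lambda/\Z$. Stalks and cones commute with direct sums, so the microstalk of $\varpi_!\mathcal K$ at our point is $E[m]$.

Finally put $\mathcal F=\iota_!\varpi_!\mathcal K$. Since $\varpi_!\mathcal K$ has compact support in the domain of $\iota$, the sheaf $\mathcal F$ is locally a finite direct sum over the sheets of $\iota$. Each covector of $N_O$ comes from exactly one sheet. Hence $\ms(\mathcal F)\subset N_O$, and by S2 the sheaf $\mathcal F$ is of type $E$.
\end{proof}

\subsection{Sheaves on the plane}

Give $\R^3$ the contact form $dy-p\,dx$. Let $L\subset\R^3$ be a Legendrian knot with \emph{generic front}. This means that the projection of $L$ to the $(x,y)$-plane has only ordinary cusps and transverse double points, all with distinct $x$-coordinates. Put
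$$\Lambda_L=\{(x,y;\,-\rho\,(dy-p\,dx)):(x,y,p)\in L,\ \rho>0\}.$$
The rotation number $\rot(L)$ of the oriented knot is the degree of its tangent direction in the contact planes. It equals half the number of cusps traversed downward minus half the number traversed upward.

Let $B$ be an open rectangle containing the front, and let $\mathcal G$ be a sheaf on $B$ with $\ms(\mathcal G)\subset\Lambda_L$. Such sheaves have the following local description \cite[Theorem 3.12]{STZ}. The sheaf is locally constant off the front. Across each arc of the front there is a map from the stalk below to the stalk above, whose cone is the microstalk. At a cusp, the composite of the maps across the two branches is a quasi-isomorphism. At a double point, the square formed by the four adjacent stalks commutes and has acyclic total complex.

The next lemma is a version of Sabloff's theorem that a Legendrian knot with a $2$-graded ruling has rotation number zero \cite{Sabloff}. The quantity counted in the proof comes from the pairing of critical values used by Barannikov \cite{Barannikov} and by Chekanov and Pushkar \cite{CP}.

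\begin{lemma}\label{plane}
If there is a sheaf $\mathcal G$ on $B$ with $\ms(\mathcal G)\subset\Lambda_L$, of type $E$, then $\rot(L)=0$.
\end{lemma}

\begin{proof}
Fix $j\in\Z$. To an arc of the front with map $f$, assign the number $\dim\coker H^j(f)$. It is finite, since the cokernel injects into $H^j$ of the microstalk. For a value of $x$ at which there is no cusp or double point, let $\beta_j(x)$ be the sum of these numbers over the arcs with that $x$-coordinate. The function $\beta_j$ is locally constant, and vanishes near both ends of $B$.

We claim that $\beta_j$ does not change at a double point. Let $A$ and $D$ be the stalks below and above it, and $C$ and $C'$ the stalks to its left and right. Let $U$ and $U'$ be the cones of $A\to C$ and $A\to C'$, with connecting maps
$$\partial:H^jU\to H^{j+1}A,\qquad\partial':H^jU'\to H^{j+1}A.$$
The arc $A\to C$ contributes $\dim\ker\partial$. Since the square is acyclic, the cone of $C\to D$ is $U'$, and its connecting map is $\partial'$ followed by $H^{j+1}A\to H^{j+1}C$. The kernel of this last map is the image of $\partial$. So the arc $C\to D$ contributes $\dim(\partial')^{-1}(\operatorname{im}\partial)$. The total contribution on the left is therefore
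$$\dim\ker\big(\partial+\partial':H^jU\oplus H^jU'\to H^{j+1}A\big).$$
This is symmetric in $U$ and $U'$, which proves the claim.

At a cusp $\kappa$, let $m_\kappa$ be the microstalk on the lower branch. The map across the lower branch is injective on cohomology, and the map across the upper branch is surjective. So the two branches together contribute $\dim H^jm_\kappa$, and the microstalk on the upper branch is $m_\kappa[1]$. As $x$ increases, $\beta_j$ gains this contribution at each left cusp and loses it at each right cusp. Hence
\begin{equation}\label{cusps}
\sum_{\kappa\text{ left}}\dim H^jm_\kappa=\sum_{\kappa\text{ right}}\dim H^jm_\kappa\qquad\text{for all }j.
\end{equation}

For a shift $m$ of $E$, put
$$\varepsilon(m)=\sum_{j=1}^{2d}(-1)^j\dim H^jm=\pm1.$$
Along the front, this sign is unchanged at double points and is reversed at cusps. So we can orient $L$ so that the arcs with $\varepsilon=1$ are exactly those traversed to the right. A left cusp is then traversed downward if and only if $\varepsilon(m_\kappa)=1$. A right cusp is traversed upward if and only if $\varepsilon(m_\kappa)=1$. Therefore
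$$2\rot(L)=\sum_{\kappa\text{ left}}\varepsilon(m_\kappa)-\sum_{\kappa\text{ right}}\varepsilon(m_\kappa),$$
and the right-hand side vanishes by \eqref{cusps}.
\end{proof}

\section{The rotation number of a sky}\label{Rotation}

By a \emph{Darboux chart} we mean an open subset of $\T$ together with a contactomorphism onto all of $(\R^3,\ker(dy-p\,dx))$.

\begin{proposition}\label{rotation}
If a sky $L_P$ is embedded and contained in a Darboux chart, then its rotation number in that chart is zero. Consequently, the fiber $\Sb_P$ is null-homotopic in $\Sb$.
\end{proposition}

\begin{proof}
Identify the chart with $\R^3$. After a contactomorphism of $\R^3$, we may assume that $L_P$ has generic front and that $dy-p\,dx$ is a positive multiple of $\alpha$. Choose $R$ so large that $L_P$ lies in the cube $|x|,|y|,|p|<R$.

Lemma \ref{tube} gives a Legendrian knot $O$ in the chart, and a sheaf $\mathcal F$ of type $E$ with $\ms(\mathcal F)\subset N_O$. A contact isotopy of $\R^3$ moves $O$ to a knot that coincides with the $p$-axis near the origin. Now apply the contact dilation $(x,y,p)\mapsto(sx,s^2y,sp)$, with $s$ large. The result is a knot $O'$ whose intersection with the cube $|x|,|y|,|p|\le2R$ is exactly the segment of the $p$-axis in that cube.

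The isotopy from $O$ to $O'$ can be cut off so as to have compact support in the chart. Lift it by Lemma \ref{lift} and apply S4. This gives a sheaf $\mathcal F'$ on $\M$ with $\ms(\mathcal F')\subset N_{O'}$, of type $E$.

Next we translate $O'$. Let $B=(-R,R)^2$, and for $c=(a,b)\in B$ put $O_c=O'+(a,b,0)$. The contact vector fields $\partial_x$ and $\partial_y$ can be cut off outside a compact neighborhood of all the knots $O_c$. Lift the cut-off fields by Lemma \ref{lift}. Let $\Psi_c$ be the flow of the first lift for time $a$, followed by the flow of the second for time $b$. Then $\Psi_c$ preserves $N$ and carries $N_{O'}$ to $N_{O_c}$.

On the part of $N$ over the chart, write $\lambda=\rho\,\pi^*(dy-p\,dx)$ with $\rho>0$. At points of $N_{O_c}$ we have $\lambda(\partial_a\Psi)=-\rho p$ and $\lambda(\partial_b\Psi)=\rho$. So S4 gives a sheaf $\mathcal K$ on $\M\times B$, of type $E$, whose microsupport away from the zero section is contained in
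$$\Lambda=\big\{\big(\eta;\ c,\ -\rho(\eta)\,(db-p(\eta)\,da)\big):\ c\in B,\ \eta\in N_{O_c}\big\}.$$

We now restrict $\mathcal K$ to $Z=\{P\}\times B$, and check the hypotheses of S3. Suppose that $\eta\in N$ lies over a point of $\M$ close to $P$. Its image $(x,y,p)$ in $\T$ lies in the cube of size $R$. By the choice of $O'$, this image belongs to $O_c$ if and only if $c=(x,y)$. Hence, over a neighborhood $W$ of $P$, the Lagrangian $\Lambda$ is parameterized by $N|_W$. It follows that $\Lambda\to\M$ is a submersion there, so the projection of $\Lambda$ is transverse to $Z$. The $db$-component of each covector of $\Lambda$ is nonzero, so none is conormal to $Z$. Finally, restriction to $T^*Z$ sends $\eta\in N\cap T_P^*\M$ to
$$\big(x,y;\,-\rho\,(db-p\,da)\big).$$
Because $L_P$ is embedded, this is an embedding, and its image is $\Lambda_{L_P}$.

By S3, the sheaf $\mathcal G=\mathcal K|_Z$ satisfies the hypothesis of Lemma \ref{plane}. Therefore $\rot(L_P)=0$. Equivalently, the loop $G|_{\Sb_P}$ is null-homotopic in the part of $S(\xi)$ over the chart. Since $G$ is a covering map, $\Sb_P$ is null-homotopic in $\Sb$.
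\end{proof}

\section{Topology of the space of solutions}\label{Topology}

We need the following facts about a closed oriented three-manifold $Q$. For the first three see \cite{AFW}; they use the prime decomposition and the geometrization theorem.

\begin{enumerate}[\bf T1.]
\item If $\pi_1(Q)$ is infinite, then its center is torsion-free. Indeed, a nontrivial free product has trivial center, and otherwise $Q$ is aspherical or is $S^2\times S^1$.
\item If the center of $\pi_1(Q)$ contains an element of infinite order, then $Q$ is Seifert fibered \cite{CJ,Gabai}, and is finitely covered by a circle bundle over a surface \cite{Scott}.
\item The universal cover of a prime summand of $Q$ is $S^3$, $\R^3$ or $S^2\times\R$. As a $\pi_1(Q)$-module, $\pi_2(Q)$ is generated by embedded spheres.
\item The Euler class of a tight cooriented contact structure on $Q$ vanishes on embedded spheres \cite{Eliashberg92}, and hence on $\pi_2(Q)$.
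\end{enumerate}

We also use Eliashberg's theorem that every tight contact structure on $\R^3$ is contactomorphic to the standard one \cite{Eliashberg93}.

\begin{lemma}\label{ball}
Every knot in the universal cover $\widetilde Q$ of a closed oriented three-manifold lies in an open subset diffeomorphic to $\R^3$.
\end{lemma}

\begin{proof}
By T3, $\widetilde Q$ is assembled from punctured copies of $S^3$, $\R^3$ and $S^2\times\R$, glued along spheres in the pattern of a tree. So the knot lies in the interior of a compact submanifold diffeomorphic to $S^3$ with finitely many open balls removed. We may assume that at least one ball is removed. Join one boundary sphere to each of the others by disjoint arcs that miss the knot. In $S^3$, a thin regular neighborhood of the removed balls and the arcs is a ball. By Alexander's theorem its complement is an open ball, and this complement contains the knot.
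\end{proof}

\begin{proof}[Proof of Theorem \ref{rays}]
Part (1) is Proposition \ref{tight}. For part (2), let $\gamma,\sigma\in\pi_1(\Sb)$ be the classes of the fibers of $\Sb\to\T$ and $\Sb\to\M$, respectively. Both bundles are oriented, so both classes are central, and
$$\pi_1(\T)=\pi_1(\Sb)/\langle\gamma\rangle,\qquad\pi_1(\M)=\pi_1(\Sb)/\langle\sigma\rangle.$$
The null geodesics represent the image of $\gamma$ in $\pi_1(\M)$, which is central. Suppose that $\pi_1(\M)$ is infinite and that this image has finite order. By T1 it is trivial, so $\gamma=\sigma^k$ for some $k\in\Z$.

The closed manifold $\T$ is oriented by $\alpha\wedge d\alpha$, and $\xi$ is tight. By T4 and the homotopy exact sequence, the fiber of $S(\xi)\to\T$ has infinite order in $\pi_1(S(\xi))$. The map $G$ sends $\gamma$ to the $\pm d$-th power of this fiber. Hence $\gamma$ has infinite order. In particular, $k\ne0$ and $\sigma\neq1$.

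It follows that the image of $\sigma$ in $\pi_1(\T)$ is central and of finite order. The group $\pi_1(\T)$ is infinite, since it surjects onto $\pi_1(\M)$. By T1 again, the image of $\sigma$ is trivial. Thus $\langle\gamma\rangle=\langle\sigma\rangle$.

Let $\Sb'\to\Sb$ be the cover corresponding to this common subgroup. It is at once the pullback of $\Sb$ to the universal cover $\widetilde\M$ and the pullback of $\Sb$ to the universal cover $\widetilde\T$. So the lifted causal geometry on $\widetilde\M$ is Zollfrei, with double fibration
$$\widetilde\T\longleftarrow\Sb'\longrightarrow\widetilde\M.$$

By Lemma \ref{embedded}, some point $P\in\widetilde\M$ has an embedded sky. By Lemma \ref{ball}, this sky lies in an open subset of $\widetilde\T$ diffeomorphic to $\R^3$. That subset is tight, by Proposition \ref{tight} applied to $\widetilde\M$. By Eliashberg's theorem it is a Darboux chart. Proposition \ref{rotation} now shows that the fiber $\Sb'_P$ is null-homotopic in $\Sb'$. Projecting to $\Sb$ gives $\sigma=1$, a contradiction.
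\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Pass to a finite cover that is oriented and time-oriented. If its fundamental group is finite, then it is finitely covered by $S^3$, which is a circle bundle over $S^2$. Otherwise, Theorem \ref{rays} gives a central element of infinite order, and T2 applies.
\end{proof}

The corollary follows because a closed three-manifold finitely covered by a circle bundle has one of the six Seifert geometries \cite{AFW,Scott}. The geometries $\R^3$ and $H^2\times\R$ correspond to the excluded products. A manifold with one of the other four is finitely covered by $S^2\times S^1$ or by one of Suhr's examples.

\section{Remaining cases}\label{Remaining}

\subsection{Immersed cones}

The proof of Lemma \ref{lift} uses the fact that the polar curves $\tilde C_P$ are embedded. Theorem \ref{rays}(2) fails if they are only required to be closed, immersed and free of inflection points.

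To see this, consider closed plane curves of positive curvature whose tangent turns twice. When parameterized by the tangent angle, they form a convex set. A circle traversed twice has positive signed area. A slightly bent triangle, traversed clockwise with a small counterclockwise loop at each vertex, has negative signed area. So some curve in this set has signed area zero. It lifts to a closed Legendrian curve $c(t)$ in the Heisenberg group $H$, with its left-invariant contact form $\alpha$.

For a lattice $\Gamma\subset H$, put
$$\M=\T=\Gamma\backslash H,\qquad\Sb=\M\times S^1,\qquad\pi(g,t)=g\,c(t).$$
At each point of $\M$, the polar curve traced out by $\pi^*\alpha$ is the orbit of $\alpha$ under the coadjoint action of the elements $c(t)^{-1}$. It is an affine image of the plane curve, so it has no inflection points. The null geodesics are the loops $t\mapsto g\,c(t)^{-1}$. They are all contractible, although $\pi_1(\M)$ is infinite.

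\subsection{Euler number zero}

Up to finite covers, the only manifolds not decided by Theorem \ref{main} and the known examples are the products $\Sigma\times S^1$ with $\Sigma$ of positive genus. If such a product is Zollfrei, then Theorem \ref{rays} shows that its twistor space is tight and that its null geodesics represent a central element of infinite order. The skies are then not contractible in $\T$, so Proposition \ref{rotation} does not apply to them. We do not know whether this case occurs.

\end{document}
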